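# Khintchine's theorem with a moving target, and a divisor-sum criterion for inhomogeneous approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\psi\ge0$ and the real shifts $\theta_q$ be arbitrary. We prove that if $\sum_q\psi(q)/\sigma_{-s}(q)=\infty$ for some $s<1$, then for almost every $x$ the inequality $|qx-a-\theta_q|<\psi(q)$ has infinitely many coprime solutions. This is known to fail for $s=1$. The result strengthens Yu's theorems on Hausdorff dimension and full measure, and proves a conjecture from his paper. We also prove Khintchine's theorem with a moving target, conjectured by Hauke and Ramírez, with an asymptotic formula for the number of solutions.

## 1. Introduction

Let $\psi:\mathbb N\to[0,\infty)$ and let $\theta=(\theta_q)$ be any real sequence. Put
$$f_q(x)=\#\{a\in\mathbb Z:|qx-a-\theta_q|<\psi(q)\},$$
and let $f_q^*(x)$ count only those $a$ that are coprime to $q$. These functions on $\mathbb T=\mathbb R/\mathbb Z$ have means $2\psi(q)$ and $2\psi(q)\varphi(q)/q$.

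Following Yu [Y1], let $W(\psi,\theta)$ be the set of $x\in[0,1]$ with $f_q^*(x)>0$ for infinitely many $q$. Define $W_0(\psi,\theta)\supseteq W(\psi,\theta)$ in the same way using $f_q$. We write $\lambda$ for Lebesgue measure, and
$$\sigma_{-s}(q)=\sum_{d\mid q}d^{-s},\qquad \tau=\sigma_0 .$$

### Previous results

For $\psi$ and $\theta$ with values in $[0,1/2]$, Yu [Y1] proved that $\dim_HW(\psi,\theta)=\dim_HW_0(\psi,0)$. He deduced this from the criterion
$$\limsup_{Q\to\infty}\frac{\sum_{q\le Q}\psi(q)\varphi(q)/q}{\big(\sum_{q\le Q}\psi(q)\tau(q)^3\log^2q\big)^{1/2}}=\infty\quad\Longrightarrow\quad\lambda(W(\psi,\theta))=1.\tag{1}$$
In [Y1, §11.3] he conjectured that $\tau(q)^3\log^2q$ can be replaced by $\tau(q)$. The strongest later results known to me are the following.

- **Arbitrary shifts.** An argument of Yu [Y2], in the form given by Michaud and Ramírez [MR], shows that $\lambda(W_0)=1$ if $\sum\psi(q)/\big(\tau(q)(\log2\tau(q))^{1+\varepsilon}\big)=\infty$.
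- **Arbitrary shifts and non-increasing $\psi$.** Hauke and Ramírez [HR, Conjecture 2] conjectured that $\sum\psi(q)=\infty$ implies $\lambda(W_0)=1$. Michaud and Ramírez [MR] proved this when $\theta$ takes finitely many values. They also proved it when $\sum\psi(q)/\big(\sqrt{\log q}\,(\log\log q)^{1+\varepsilon}\big)=\infty$, with refinements by further iterated logarithms.
- **Constant shifts.** Suppose $\sum\psi(q)\varphi(q)/q=\infty$. Then $\lambda(W(\psi,0))=1$, by Koukoulopoulos and Maynard [KM]. Without coprimality, $\lambda(W_0)=1$ for constant rational shifts [BHV] and, by a recent preprint [O], for all constant shifts.
- **Counterexamples.** The same divergence condition does not imply $\lambda(W)=1$ for moving shifts [HR], or even for a constant non-zero rational shift [HMP, HL].

### New results

**Theorem 1.** *Let $\psi$ and $\theta$ be arbitrary. If*
$$\sum_{q\ge1}\frac{\psi(q)}{\sigma_{-s}(q)}=\infty\quad\text{for some }s<1,\tag{2}$$
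*then $\lambda(W(\psi,\theta))=1$.*

*Further, suppose that $\psi(q)/q\to0$, and let $\Phi$ be a dimension function with $\Phi(r)/r$ monotonic. If $\sum_q q\,\Phi(\psi(q)/q)/\sigma_{-s}(q)=\infty$ for some $s<1$, then $\mathcal H^\Phi(W(\psi,\theta))=\mathcal H^\Phi([0,1])$.*

The range $s<1$ is best possible. Indeed $\sigma_{-1}(q)\asymp q/\varphi(q)$, so by [HMP, HL] the statement fails for $s=1$, even when $\theta_q=1/2$ for all $q$.

By Cauchy–Schwarz, the hypothesis of (1) and that of Yu's conjecture each imply $\sum\psi(q)/\tau(q)=\infty$. So the case $s=0$ already proves his conjecture. Since $\log\sigma_{-s}(q)\ll_s(\log q)^{1-s}$ for $0<s<1$, condition (2) holds whenever
$$\sum_q\psi(q)\exp(-(\log q)^\varepsilon)=\infty\quad\text{for some }\varepsilon>0.$$
The corresponding factor in [Y1, Corollary 1.4] is $\exp\big((3\log2+o(1))\log q/\log\log q\big)$.

For monotonic $\psi$ no extra divergence is needed.

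**Theorem 2.** *There is an absolute constant $c>0$ with the following property. Let $\theta$ be arbitrary, let $\psi$ be non-increasing, and suppose that $\Psi(Q)=\sum_{q\le Q}\psi(q)\to\infty$. Then for almost every $x$, as $Q\to\infty$,*
$$\sum_{q\le Q}f_q(x)=2\Psi(Q)+O(\Psi(Q)^{1-c}),\qquad\sum_{q\le Q}f_q^*(x)=2\sum_{q\le Q}\frac{\psi(q)\varphi(q)}q+O(\Psi(Q)^{1-c}).$$
*In particular, the Hauke–Ramírez conjecture is true.*

Both theorems follow from an estimate that is uniform in $\psi$ and $\theta$.

**Theorem 3.** *For $0<s<1$ there is $c=c(s)\in(0,1)$ such that for every finite $S\subset\mathbb N$,*
$$\Big\|\sum_{q\in S}\big(f_q-2\psi(q)\big)\Big\|_{L^1(\mathbb T)}+\Big\|\sum_{q\in S}\Big(f^*_q-\frac{2\psi(q)\varphi(q)}q\Big)\Big\|_{L^1(\mathbb T)}\ll_s\Big(\sum_{q\in S}\psi(q)\sigma_{-s}(q)\Big)^{1-c}.$$

The results of [KM, BHV, O] remain stronger than Theorem 1 in the special cases they treat. We do not settle the weak Duffin–Schaeffer problem with a moving target [HR, Question 1], or the two questions in [Y1, §11.2].

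### Method

We delete a small part of each approximation set before computing a second moment. Schmidt [S] did this for a constant shift by means of shift-reduced fractions. For arbitrary shifts we find the parts to delete combinatorially.

Section 3 shows that the pairs of denominators with large overlap lie mostly in dense blocks with a common gcd. It adapts the extremal method of Koukoulopoulos–Maynard [KM], Green–Walker [GW] and Hauke–Vazquez Saez–Walker [HVW]. Section 4 shows that many overlaps in a dense block occur at the same place, whatever the shifts are. Section 5 carries out the deletion, and Section 6 proves the theorems.

Apart from elementary facts such as $\tau(n)\ll_\varepsilon n^\varepsilon$, the only external result used is the mass transference principle. It is needed only for the Hausdorff measure statement.

## 2. Notation and elementary lemmas

Fix $0<s<1$. Implied constants may depend on $s$ and on other fixed parameters such as $\varepsilon$. We write $\|\cdot\|$ for the distance to $\mathbb Z$. If $\sigma_{-s}(q)\le w$, then for $z\ge1$,
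$$\#\{d\mid q:d\le z\}\le wz^s,\qquad\sum_{d\mid q,\ d\ge z}\frac1d\le wz^{s-1}.\tag{3}$$
For a pair $(q,r)$ of positive integers we always write
$$g=\gcd(q,r),\qquad q'=q/g,\qquad r'=r/g,\qquad h(q,r)=\max(q',r').$$
The *height* $h$ satisfies $h(q_1,q_3)\le h(q_1,q_2)h(q_2,q_3)$.

We regard a set of ordered pairs as a bipartite graph. If the vertices have weights, the *mass* of an edge is the product of the weights of its endpoints. The *degree* of a vertex is the total weight of its neighbours.

**Pruning.** Suppose the edges have total mass $e>0$ and the two sides have masses at most $x$ and $y$. Repeatedly delete left vertices of degree less than $e/(4x)$ and right vertices of degree less than $e/(4y)$. This leaves edge mass at least $e/2$, and every remaining degree is at least the corresponding threshold.

The first lemma is a form of Vinogradov's lemma.

**Lemma 4.** *Let $U,L$ be positive integers with $U\ge2L$, and let $0<\rho\le1/(8L)$. Suppose $\|m\xi\|\le\rho$ for at least $U/L$ integers $m\in[U,2U)$. Then $\|d\xi\|\le32L^2\rho/U$ for some integer $1\le d\le2L$.*

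*Proof.* Two of these integers differ by some $d\le2L$, so $\delta=\|d\xi\|\le2\rho$. We may assume $\delta>0$. Along a residue class modulo $d$, the point $m\xi$ moves in steps of length $\delta$, through a total distance at most $\delta U/d$. It makes at most $\delta U/d+2$ visits to $[-\rho,\rho]$ modulo $1$. Each visit contains at most $2\rho/\delta+1\le4\rho/\delta$ terms. Summing over the classes gives $U/L\le4\rho U+8d\rho/\delta$, and the bound follows. ∎

**Lemma 5.** *Let $U,V,L,H$ be positive integers with $4L^2H\le V$. In a bipartite graph, let $X$ be a set of at most $U$ left vertices. Suppose at least $V/L$ integers in $[V,2V)$ are right vertices with at least $U/L$ neighbours in $X$. Then two of them, $n_1$ and $n_2$, satisfy $H\le n_1-n_2\le4L^2H$ and have at least $U/(2L^2)$ common neighbours in $X$.*

*Proof.* Some interval of $4L^2H$ consecutive integers contains at least $2LH$ of these vertices. Choose $2L$ of those in one class modulo $H$. The sizes of their neighbourhoods in $X$ have sum $T\ge2U$. By Cauchy–Schwarz, the sizes of the intersections, summed over ordered pairs of distinct chosen vertices, total at least $T^2/U-T\ge2U$. There are fewer than $4L^2$ such pairs. ∎

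The next lemma is a variant of the sparse partitions of Awerbuch and Peleg [AP]. The proof uses a random ordering, as in [CKR].

**Lemma 6.** *Let a graph have at most $n$ vertices, where $n\ge2$, and let $k\in\mathbb N$. One can assign to each vertex $x$ a root $\pi(x)$, a vertex at distance at most $2k$ from $x$, so that $\pi$ takes $O(kn^{1/k}\log n)$ values on each closed neighbourhood.*

*Proof.* Let $\mathcal B(x,j)$ be the ball of radius $j$ about $x$. For each $x$ there is $j=j(x)\in\{0,2,\dots,2k-2\}$ with $|\mathcal B(x,j+2)|\le n^{1/k}|\mathcal B(x,j)|$. Order the vertices uniformly at random, and let $\pi(x)$ be the first element of $\mathcal B(x,j(x))$.

If $x\in\mathcal B(z,1)$ and $j=j(x)$, then $\mathcal B(x,j)\subseteq\mathcal B(z,j+1)\subseteq\mathcal B(x,j+2)$. Put $\ell=\lceil3n^{1/k}\log n\rceil$. The probability that $\pi(x)$ is not among the first $\ell$ elements of $\mathcal B(z,j+1)$ is at most $(1-n^{-1/k})^\ell\le n^{-3}$. So some ordering avoids this event for all pairs $(x,z)$. For that ordering, $\pi$ takes at most $k\ell$ values on each $\mathcal B(z,1)$. ∎

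## 3. Pairs with a large common divisor

In this section $S\subset\mathbb N$ is finite and carries positive weights $\mu(q)$. We also write $\mu$ for the mass of a set of vertices or edges. Assume that
$$R\ge2,\qquad\mu(S)\le R,\qquad\sigma_{-s}(q)\le w\le R\quad(q\in S).$$
Call $E\subseteq S\times S$ *admissible* if $\mu(q)\le1/r'$ and $\mu(r)\le1/q'$ for all $(q,r)\in E$.

A *block* of $E$, with parameters $(g,U,V)$, consists of the pairs in $E$ with gcd $g$, $q'\in[U,2U)$ and $r'\in[V,2V)$. Here $U,V\in\{1,2,4,\dots\}$. If $E$ is admissible, the two sides of a block have masses at most $U/V$ and $V/U$. Thus every block has mass at most $1$.

**Proposition 7.** *Let $\varepsilon>0$ and $0<\eta\le1$. If $E$ is admissible and all its blocks have mass at most $\eta$, then*
$$\mu(E)\ll_\varepsilon1+wR^{1+\varepsilon}\eta^{(1-s)/2}.$$
*In particular, $\mu(E)\ll_\varepsilon wR^{1+\varepsilon}$ for every admissible $E$.*

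We first prove a version with polynomial losses.

**Lemma 8.** *There is $C=C(s)>0$ such that every admissible $E$ with $\mu(E)\ge1$ has a block of mass at least $R^{-C}$.*

*Proof.* Let $p_0$ be a large absolute constant. For non-empty $F\subseteq E$, define the following quantities:

- $e=\mu(F)$, and $x,y$ are the masses of the two projections of $F$;
- $a$ is the gcd of all the $q'$, and $b$ is the gcd of all the $r'$, over $(q,r)\in F$;
- $\nu$ is the number of primes $p\le p_0$ for which both $v_p(q)$ and $v_p(r)$ are constant on $F$.

Choose $F$ to maximise
$$\mathcal Q(F)=10^\nu\,e\,(ab)^{3/10}(xy)^{-2/3}.$$
Then $\mathcal Q(F)\ge\mathcal Q(E)\ge R^{-4/3}$. Note that $\gcd(q/a,r/b)=g$ on $F$.

*Step 1: the valuations concentrate.* Fix a prime $p$. Let $x_i$ be the proportion of left mass with $v_p(q/a)=i$, and $y_j$ the proportion of right mass with $v_p(r/b)=j$. Let $m_{ij}$ be the proportion of edge mass satisfying both conditions. Passing to these edges multiplies $ab$ by at least $p^{|i-j|}$. Maximality therefore gives
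$$m_{ij}\le(x_iy_j)^{2/3}p^{-0.3|i-j|}.\tag{4}$$
By Cauchy–Schwarz, for any $d\in\mathbb Z$ and any set of indices $i$,
$$\sum_i(x_iy_{i+d})^{2/3}\le\Big(\sum_ix_i\Big)^{2/3}\Big(\sum_iy_{i+d}\Big)^{2/3}.\tag{5}$$

Suppose $p\le p_0$ and the two valuations are not both constant. Then (4) holds with an extra factor $1/10$. This gives $1\le\frac1{10}\sum_{d\in\mathbb Z}2^{-0.3|d|}<1$, a contradiction. So $i$ and $j$ are constant. By the definition of $a$ and $b$ they are equal, and we call their common value $k_p$.

Now let $p>p_0$. By (4) and (5),
$$1\le\sum_i(x_iy_i)^{2/3}+O(p^{-0.3})\le\max_i(x_iy_i)^{1/6}+O(p^{-0.3}).$$
Hence some $k=k_p$ satisfies $z:=2-x_k-y_k\ll p^{-0.3}$. We have $m_{kk}\le(x_ky_k)^{1/2}\le1-z/2$. The terms with exactly one index equal to $k$ total $O(p^{-0.3}z^{2/3})$. By (5), those with neither index equal to $k$ total $O(z^{4/3})$. So $z\ll p^{-0.3}z^{2/3}+z^{4/3}$, which gives $z\ll p^{-0.9}$ when $p_0$ is large. Consequently
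$$\sum_{|i-k|+|j-k|\ge2}m_{ij}\ll p^{-0.6}z^{2/3}+z^{4/3}\ll p^{-1.2}.$$

Put $N=\prod_pp^{k_p}$, which is a finite product. If $p_0$ is large enough, edges of total mass at least $e/2$ satisfy
$$|v_p(q/(aN))|+|v_p(r/(bN))|\le1\quad\text{for every prime }p.$$
Prune these edges to obtain a non-empty graph $F'$ with left degrees at least $e/(8x)$ and right degrees at least $e/(8y)$. Write $q/(aN)=u/v$ and $r/(bN)=\tilde u/\tilde v$ in lowest terms. On $F'$ we have
$$g=\frac N{v\tilde v},\qquad q'=au\tilde v,\qquad r'=b\tilde uv.\tag{6}$$
In particular $\tilde v\mid q$ and $v\mid r$.

*Step 2: the degrees are large.* Let $u_0$ and $\tilde u_0$ be the largest values of $u$ and $\tilde u$ in $F'$, attained at vertices $q_0$ and $r_0$. A neighbour $r$ of $q_0$ is determined by $\tilde u\le\tilde u_0$ and $\tilde v\mid q_0$, and has weight at most $1/(au_0\tilde v)$. Summing with (3), and arguing symmetrically at $r_0$, gives
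$$\frac e{8x}\le\frac{R\tilde u_0}{au_0},\qquad\frac e{8y}\le\frac{Ru_0}{b\tilde u_0}.\tag{7}$$
Thus $e^2/(xy)\le64R^2/(ab)$. Since also $e\le xy$,
$$R^{-4}\le\mathcal Q(F)^3\ll\frac{e^3(ab)^{0.9}}{(xy)^2}\ll\min\big(R^2(ab)^{-0.1},\ e(ab)^{0.9}\big).$$
It follows that $ab\le R^{O(1)}$ and $e\ge R^{-O(1)}$. All degrees in $F'$ are therefore at least $R^{-O(1)}$. By (7), both $u_0/\tilde u_0$ and $\tilde u_0/u_0$ are at most $R^{O(1)}$.

*Step 3: finding the block.* By (3), the neighbours of $q_0$ with $\tilde u\le\tilde u_0/L$ or $\tilde v\ge L$ have mass at most $2R(\tilde u_0/u_0)L^{s-1}$. For a suitable $L=R^{O(1)}$, the other neighbours have mass at least $R^{-O(1)}$.

Let $r$ be one of these other neighbours. Each neighbour of $r$ has weight at most $L/(\tilde u_0v)$, where $v\mid r$. So the neighbours of $r$ with $u\le u_0/L'$ or $v\ge L'$ have mass at most $2RL(u_0/\tilde u_0)(L')^{s-1}$. For a suitable $L'=R^{O(1)}$, this is less than half the degree of $r$.

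We have found edges of mass at least $R^{-O(1)}$ on which $v,\tilde v\le R^{O(1)}$, and on which $u$ and $\tilde u$ each vary by a factor of at most $R^{O(1)}$. By (6), they lie in at most $R^{O(1)}$ blocks. ∎

*Proof of Proposition 7.* By Lemma 8, the blocks of mass less than $R^{-C}$ have total mass less than $1$. Discard them, and call the other blocks *heavy*. There are at most $R^{C+2}$ heavy blocks, and each satisfies
$$R^{-C-1}\le U/V\le R^{C+1}.\tag{8}$$
In a heavy block, a left vertex thus has weight at most $R^{C+1}/U$, and a right vertex has weight at most $R^{C+1}/V$.

Say that $g$ is *attached* to $q\in S$ if $q$ occurs, on either side, in a heavy block with gcd $g$. Fix an integer $k>(C+2)/\varepsilon$. Put $H=R^{3C+6}$ and $T=H^{2k}$, and let $\tau_T(n)$ count the divisors of $n$ that are at most $T$. We discard two kinds of vertices.

(a) Discard $q$ if two integers attached to it have height greater than $H$. We can label these $g,\tilde g$ so that $d=\tilde g/\gcd(g,\tilde g)>H$, and then $d\mid q/g$. For a fixed side of a heavy block with gcd $g$, and a fixed $\tilde g$, such vertices have mass at most $2R^{C+1}/H$. The total mass is $O(R^{3C+5}/H)=O(1/R)$.

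(b) Discard $q$ if $\tau_T(q/g)>R^\varepsilon$ for some attached $g$. For fixed $j$, the divisor bound gives
$$\sum_{n<2U}\tau_T(n)^j\le\sum_{d_1,\dots,d_j\le T}\frac{2U}{\operatorname{lcm}(d_1,\dots,d_j)}\le2U\sum_{l\le T^j}\frac{\tau(l)^j}l\ll UR.$$
These vertices therefore have total mass $O(R^{2C+4-j\varepsilon})$. This is $O(1/R)$ for a suitable $j$.

The edges lost in (a) and (b) have mass $O(1)$.

Form a graph on the gcds of the heavy blocks, joining two when their height is at most $H$. Lemma 6 gives roots $N=\pi(g)$ with $h(g,N)\le T$. The integers attached to a surviving vertex form a clique, so they have $O(R^\varepsilon)$ roots. For a surviving edge $(q,r)$ put
$$g^+=\frac g{\gcd(g,N)},\qquad g^-=\frac N{\gcd(g,N)},\qquad v=\gcd(q',g^-),\qquad\tilde v=\gcd(r',g^-).$$
All four numbers are at most $T$. Since $g\mid q$,
$$gv=\gcd(q,\operatorname{lcm}(g,N))=\operatorname{lcm}(g,\gcd(q,N))=\gcd(q,N)\,g^+.\tag{9}$$
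Divide the surviving edges into *cells* according to $(g,U,V,v,\tilde v)$. Consider the cells with $v\in[P,2P)$ and $\tilde v\in[\tilde P,2\tilde P)$, for one of the $O(\log^2R)$ dyadic choices of $P,\tilde P$.

We count those cells that contain a given left vertex $q$.

- There are $O(R^\varepsilon)$ choices of $N$.
- By (9), $g^+$ divides $q/\gcd(q,N)$. Fix one $g_0$ attached to $q$ with root $N$. Then $q/\gcd(q,N)$ divides $(q/g_0)g_0^+$. So there are at most $\tau_T(q/g_0)\tau(g_0^+)\ll R^{2\varepsilon}$ choices of $g^+$.
- By (3), there are $O(wP^s)$ choices of $v$. Now (9) determines $g$, and hence $U$.
- There are $O(\log R)$ choices of $V$ by (8), and $O(R^\varepsilon)$ choices of $\tilde v\mid g^-$.

Thus a left vertex lies in $O(wR^{5\varepsilon}P^s)$ of these cells. Symmetrically, a right vertex lies in $O(wR^{5\varepsilon}\tilde P^s)$ of them. Let $x_\Gamma,y_\Gamma$ be the masses of the two sides of a cell $\Gamma$. Cauchy–Schwarz gives
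$$\sum_\Gamma(x_\Gamma y_\Gamma)^{1/2}\ll wR^{1+5\varepsilon}(P\tilde P)^{s/2}.$$
Since $v\mid q'$ and $\tilde v\mid r'$, we have $x_\Gamma\le2U/(PV)$ and $y_\Gamma\le2V/(\tilde PU)$. Therefore
$$\mu(\Gamma)\le(x_\Gamma y_\Gamma)^{1/2}\min\Big(\eta,\frac4{P\tilde P}\Big)^{1/2}\ll(x_\Gamma y_\Gamma)^{1/2}\eta^{(1-s)/2}(P\tilde P)^{-s/2}.$$
Sum over $\Gamma$, $P$ and $\tilde P$, and replace $\varepsilon$ by $\varepsilon/6$. ∎

## 4. Many intersections force a common point

**Proposition 9.** *There is an absolute constant $C_1\ge1$ with the following property. Let $K\ge2$, $0<t\le K^{-C_1}$ and $U,V\in\mathbb N$. Let $\Gamma$ be a set of at least $UV/K$ coprime pairs $(m,n)\in[U,2U)\times[V,2V)$. Suppose that real numbers $\alpha_m,\beta_n$ and points $z_{mn}\in\mathbb T$ satisfy*
$$\|mz_{mn}-\alpha_m\|\le t/V,\qquad\|nz_{mn}-\beta_n\|\le t/U\qquad((m,n)\in\Gamma).\tag{10}$$
*Then some arc of length $K^{C_1}t/(UV)$ contains $z_{mn}$ for at least $K^{-C_1}UV$ pairs of $\Gamma$.*

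*Proof.* Write $A\lesssim B$ for $A\le K^{O(1)}B$ with an absolute exponent. Let $C_0$ be an absolute constant, chosen large in terms of all the exponents that occur in Steps 1–4. We take $C_1\ge2C_0+2$.

If $V<K^{C_0}$, every $z_{mn}$ is within $t/(UV)$ of a solution of $nz=\beta_n$ in $\mathbb T$. There are at most $2V^2$ such solutions in all, so the pigeonhole principle finishes the proof. The same applies to $U$. We may thus assume $U,V,1/t\ge K^{C_0}$. By (10), every edge satisfies
$$\|n\alpha_m-m\beta_n\|\le4t.$$

*Step 1: normalisation.* Prune $\Gamma$, using unit weights, and apply Lemma 5 with $H=1$. This gives $n_1,n_2$ with $1\le\ell:=n_1-n_2\lesssim1$ and with $\gtrsim U$ common neighbours. Put $y=\beta_{n_1}-\beta_{n_2}$. Each common neighbour $m$ satisfies $\|\ell\alpha_m-my\|\le8t$.

Keep only the $\gtrsim UV$ edges at these $m$. Replace $\alpha_m,\beta_n,z_{mn}$ by
$$\ell\alpha_m-my,\qquad\ell\beta_n-ny,\qquad\ell z_{mn}-y.$$
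Then (10) holds with $\ell t$ in place of $t$. It suffices to prove the conclusion for the new points, because the preimage of an arc under $z\mapsto\ell z-y$ consists of $\ell$ arcs that are no longer.

Prune again. We obtain a non-empty graph with sides $X,Y$, left degrees at least $V/K_1$ and right degrees at least $U/K_1$, where $K_1\lesssim1$. For $m\in X$ write $\alpha_m\equiv m\gamma_m\pmod1$, with a real *slope* $\gamma_m$ satisfying $|\gamma_m|\le8t/U$. On every edge,
$$\|m(n\gamma_m-\beta_n)\|\lesssim t.\tag{11}$$
Counting edges gives the following fact.

**(E)** If $X'\subseteq X$ is non-empty, at least $V/(2K_1)$ elements of $Y$ have at least $|X'|/(2K_1)$ neighbours in $X'$. The symmetric statement holds for subsets of $Y$.

*Step 2: a contraction property.* Let $0<\delta\le16t/U$, and suppose $|\gamma_m-\gamma|\le\delta$ for all $m$ in some $X'\subseteq X$. Let $Y'\subseteq Y$ consist of $\gtrsim V$ vertices, each with $\gtrsim U$ neighbours in $X'$. We claim:

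**(C)** There are $n_1,n_2\in Y'$ with $\gtrsim U$ common neighbours in $X'$, such that all their common neighbours $m\in X$ with $|\gamma_m-\gamma|\le\delta$ have slopes in one interval of length $\lesssim t\delta+t/(UV)$.

Let $L$ be an integer with $2\le L\lesssim1$ that bounds the implied factors in these hypotheses and in (11). Apply Lemma 5 with
$$H=\big\lfloor L^{-20}\min(V,1/(\delta U))\big\rfloor\ge1.$$
Put $l=n_1-n_2$ and $\xi=\beta_{n_1}-\beta_{n_2}-l\gamma$. Then $l\delta U\le4L^{-18}$, and every common neighbour satisfies
$$\|m(l(\gamma_m-\gamma)-\xi)\|\le2Lt.\tag{12}$$
Hence $\|m\xi\|\le9L^{-18}$ for the common neighbours in $X'$, of which there are at least $U/(2L^2)$. Lemma 4 gives $1\le d\le4L^2$ and a real $\zeta\equiv d\xi\pmod1$ with $|\zeta|\le1152L^{-14}/U$.

Let $m$ be any common neighbour with $|\gamma_m-\gamma|\le\delta$. The real number $m(dl(\gamma_m-\gamma)-\zeta)$ has absolute value at most $32L^{-16}+2304L^{-14}<1/2$. By (12), its absolute value is then at most $2dLt$. So
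$$\Big|\gamma_m-\gamma-\frac\zeta{dl}\Big|\le\frac{2Lt}{HU}\lesssim t\delta+\frac t{UV},$$
which proves (C).

*Step 3: the slopes concentrate.* Let $I$ be a shortest closed interval containing $\gamma_m$ for at least $U/(2K_1)$ elements $m\in X$, and let $\delta$ be its length. We claim that $\delta\le K^{C_2}t/(UV)$ for a large absolute $C_2$. Suppose not. We use (C) in two rounds, with implied exponents that do not depend on $C_2$ or $C_0$. If $C_2$ and $C_0$ are large, the interval supplied by (C) has length at most one tenth of the parameter to which it is applied.

First apply (E) and (C) to $X'=\{m\in X:\gamma_m\in I\}$. This gives a set $X_2$ of size $\gtrsim U$ whose slopes lie in an interval of length $\delta/10$. Let $\gamma$ be one of these slopes. By (E), there is a set $Y_2$ of $\gtrsim V$ vertices, each with $\gtrsim U$ neighbours in $X_2$. By (E) again, there is a set $X_3$ of at least $U/(2K_1)$ vertices, each with $\gtrsim V$ neighbours in $Y_2$.

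Fix $m\in X_3$ and put $\delta'=\max(\delta,|\gamma_m-\gamma|)\le16t/U$. Apply (C) with parameter $\delta'$, with $X'=X_2$, and with $Y'$ the set of neighbours of $m$ in $Y_2$. Both $m$ and some element of $X_2$ are common neighbours of the resulting pair. Hence
$$|\gamma_m-\gamma|\le\delta'/10+\delta/10\le\delta'/5.$$
This forces $\delta'=\delta$. All slopes of $X_3$ thus lie in an interval of length $2\delta/5$, contrary to the choice of $I$.

*Step 4: conclusion.* Fix $C_2$ and absorb it into the notation $\lesssim$. Take $\gamma\in I$, and replace $z_{mn},\alpha_m,\beta_n$ by $z_{mn}-\gamma$, $\alpha_m-m\gamma$, $\beta_n-n\gamma$. Let $X'$ consist of the vertices whose slopes were in $I$. On edges with $m\in X'$ we now have
$$\|\alpha_m\|\lesssim t/V,\qquad\|mz_{mn}\|\lesssim t/V,\qquad\|m\beta_n\|\lesssim t.$$
By (E), $\gtrsim V$ values of $n$ have $\gtrsim U$ neighbours in $X'$. For each, Lemma 4 gives $1\le d_n\lesssim1$ with $\|d_n\beta_n\|\lesssim t/U$. Restrict to the most frequent value $d$ of $d_n$. On $\gtrsim UV$ edges,
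$$\|mdz_{mn}\|\lesssim t/V,\qquad\|ndz_{mn}\|\lesssim t/U.$$
So $dz_{mn}$ is at distance $\lesssim t/(UV)$ from both a multiple of $1/m$ and a multiple of $1/n$. Distinct such multiples are at least $1/(4UV)$ apart, so these two coincide. Since $\gcd(m,n)=1$, they equal $0$ in $\mathbb T$. Thus $z_{mn}$ is at distance $\lesssim t/(UV)$ from one of the $d$ multiples of $1/d$. The pigeonhole principle completes the proof. ∎

## 5. Deleting the large overlaps

In this section $S$ is finite, $0<\psi(q)\le1/2$ on $S$, and
$$\sum_{q\in S}\psi(q)\le\Lambda,\qquad\sigma_{-s}(q)\le w\le\Lambda\quad(q\in S).$$
Put
$$A_q=\{x\in\mathbb T:\|qx-\theta_q\|<\psi(q)\},\qquad D=D(q,r)=\max(\psi(q)r',\psi(r)q').$$
We use the standard estimate
$$\lambda(A_q\cap A_r)\le4\psi(q)\psi(r)+\frac{2\psi(q)\psi(r)}D,\qquad\text{where}\quad\frac{\psi(q)\psi(r)}D=\min\Big(\frac{\psi(q)}{q'},\frac{\psi(r)}{r'}\Big).\tag{13}$$
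To see this, note that as $a$ runs modulo $q$, the point $ra/q$ runs $g$ times through the multiples of $1/q'$. So any translate of $\{a/q\}$ has at most $2\psi(r)q+g$ points in $A_r$. Integrate over an interval of translates of length $2\psi(q)/q$, and use symmetry in $q,r$.

For $E\subseteq S\times S$, let $\operatorname{cost}(E)$ be the infimum of $\sum_q\lambda(Z_q)$ over measurable sets $Z_q\subseteq A_q$ such that
$$A_q\cap A_r\subseteq Z_q\cup Z_r\quad\text{for all }(q,r)\in E.$$
The cost is subadditive in $E$ and is unaffected by reversing pairs. It is at most $2\Lambda$, and at most $\sum_E\lambda(A_q\cap A_r)$. In bounding it we may ignore pairs with $A_q\cap A_r=\varnothing$, and we always do so.

**Proposition 10.** *There are $B\ge1$ and $c>0$, depending only on $s$, with the following property. If $M\ge1$ and all pairs in $E$ satisfy $M\le h(q,r)<2M$ and $D\le M^{-B}$, then $\operatorname{cost}(E)\ll w\Lambda M^{-c}$.*

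*Proof.* Put $\delta=1-s$, $\kappa=\delta^2/8$, $k=\lceil12/(\delta\kappa)\rceil$ and $B=22k+4$. We may assume that $M$ is large. Orient each pair so that $q'\ge r'$. Note that $\psi(q),\psi(r)\le M^{-B}$.

By (13) and (3), the pairs with $r'\le M^{\delta/2}$ have total overlap
$$\ll M^{\delta/2}\sum_q\psi(q)\sum_{q'\mid q,\ q'\ge M}\frac1{q'}\le w\Lambda M^{-\delta/2}.$$
So we may assume $r'>M^{\delta/2}$ on $E$.

*Step 1: roots.* Put $x_q=\theta_q/q$. For $G\in\mathbb N$ let
$$S_G=\{q\in S:G\mid q,\ q/G<2M\}.$$
Join $q,\tilde q\in S_G$ if $(q,r),(\tilde q,r)\in E$ for some $r$. Let $\pi_G$ be given by Lemma 6. It takes $O(M^{2/k})$ values on each closed neighbourhood.

Let $(q,r)\in E$ with $q\in S_G$, and put $l=\operatorname{lcm}(q,r)=qr'=rq'$. Since $A_q$ meets $A_r$, we have $\|l(x_q-x_r)\|\le4M^{1-B}$. Also $\|l(x-x_r)\|\le2M^{1-B}$ for every $x\in A_r$. So $G(x_q-x_r)$ and $G(x-x_q)$ are both within $6M^{1-B}$ of fractions with denominator $l/G<4M^2$.

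Whenever $(q,r)\in E$ for some $q\in S_G$, let $q_*$ be the least such $q$, and set $o(r,G)=\pi_G(q_*)$. Add the preceding relations along a path of length at most $2k$ from $q_*$ to its root. This gives a positive integer $\Delta(r,G)\le(4M^2)^{4k+1}\le M^{11k}$, depending only on $r$ and $G$, such that
$$G(x-x_{o(r,G)})\ \text{ is within }M^{2-B}\text{ of a multiple of }1/\Delta(r,G),\quad\text{for all }x\in A_r.\tag{14}$$

*Step 2: choosing $G$.* Given $(q,r)\in E$, start with $G=g$. As long as $e=\gcd(q/G,\Delta(r,G))$ exceeds $M^{1/k}$, replace $G$ by $Ge$. We have $q\in S_G$ throughout, and the process stops within $2k$ steps. For the final $G$, put $n=q/G$. Then
$$\gcd(n,\Delta(r,G))\le M^{1/k}.\tag{15}$$
Each step multiplies $G$ by a divisor of $\Delta(r,G)$. By the divisor bound, for given $r$ and $r'$ there are $O(M^\kappa)$ possible final values of $G$. The pairs with $n\le M^\kappa$ therefore have total overlap
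$$\ll M^{2\kappa}\sum_r\psi(r)\sum_{r'\mid r,\ r'>M^{\delta/2}}\frac1{r'}\le w\Lambda M^{-\delta^2/4}.$$

*Step 3: the pairs with $n>M^\kappa$.* Fix $q$, a final value $G=q/n$, and a root $o$. Let $Z$ be the union of $A_q\cap A_r$ over the pairs $(q,r)$ with this final value and with $o(r,G)=o$.

The arcs of $A_q$ have centres $x_q+a/q$. Suppose $x,\tilde x\in Z$ lie in the arcs indexed by $a,\tilde a$, and let $\Delta,\tilde\Delta$ be the corresponding integers in (14). Then $(a-\tilde a)/n$ is within $4M^{2-B}$ of a fraction with denominator $\Delta\tilde\Delta$. Since $n\Delta\tilde\Delta\le2M^{22k+1}$ and $B=22k+4$, the two fractions are equal. By (15), the reduced denominator of $(a-\tilde a)/n$ is at most $\gcd(n,\Delta\tilde\Delta)\le M^{2/k}$.

The indices of the arcs meeting $Z$ thus occupy at most $M^{4/k}$ classes modulo $n$. Hence $\lambda(Z)\le2\psi(q)M^{4/k}/n$. For given $q$ and $G$ there are $O(M^{2/k})$ possible roots, because $q_*$ is equal or adjacent to $q$. Deleting all these sets $Z$ from the corresponding $A_q$ costs
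$$\ll M^{6/k}\sum_q\psi(q)\sum_{n\mid q,\ n>M^\kappa}\frac1n\le w\Lambda M^{6/k-\delta\kappa}\le w\Lambda M^{-\delta\kappa/2}.\qquad∎$$

**Proposition 11.** *Let $B$ be as in Proposition 10. There is $c=c(s)>0$ with the following property. If $0<t\le1/\Lambda$ and all pairs in $E$ satisfy $t/2<D\le t$ and $h(q,r)\ge t^{-1/B}$, then $\operatorname{cost}(E)\ll w\Lambda t^c$.*

*Proof.* We may assume that $t$ is small. Put
$$\mu=\psi/t,\qquad R=\Lambda/t\le t^{-2},\qquad K=t^{-1/(6BC_1)}.$$
Then $E$ is admissible.

Suppose a block $(g,U,V)$ has mass greater than $2/K$. It has at most $UV$ edges, each of mass at most $1/(UV)$. So at least $UV/K$ of its edges have mass at least $1/(KUV)$. For each of these, write $(q,r)=(gm,gn)$, choose $x\in A_q\cap A_r$, and put $z_{mn}=gx$. Then (10) holds with $\alpha_m=\theta_{gm}$ and $\beta_n=\theta_{gn}$. Proposition 9 gives a set $E'$ of edges with $\mu(E')\ge K^{-C_1-1}$ whose points $z_{mn}$ lie in one arc of length $K^{C_1}t/(UV)$.

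Let $\tilde x$ be any other point of $A_q\cap A_r$. Then $g(\tilde x-x)$ is within $2t/(UV)$ of both a multiple of $1/m$ and a multiple of $1/n$. Since $t<1/16$ and $\gcd(m,n)=1$, this implies $\|g(\tilde x-x)\|\le2t/(UV)$.

All intersections belonging to $E'$ thus lie in one set $\{x:gx\in J\}$, where $J$ is an arc. This set has measure $\lambda(J)\le5K^{C_1}t/(UV)$. Delete it from the at most $U$ sets on the left of the block, or from the at most $V$ sets on the right. Taking the better choice gives
$$\operatorname{cost}(E')\le\frac{5K^{C_1}t}{\max(U,V)}\le10K^{C_1}t^{1+1/B}.$$

Remove $E'$ from $E$, and repeat until all blocks have mass at most $2/K$. By Proposition 7 there are $O(wR^{1+\varepsilon}K^{C_1+1})$ steps. Their total cost is
$$\ll w\Lambda R^\varepsilon K^{2C_1+1}t^{1/B}\le w\Lambda t^{1/(2B)-2\varepsilon}.$$
By (13), each remaining edge has overlap at most $12t\mu(q)\mu(r)$. Proposition 7, with $\eta=2/K$, bounds the total remaining overlap by
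$$O\big(t+w\Lambda t^{-2\varepsilon}K^{-(1-s)/2}\big).$$
Choosing $\varepsilon$ small in terms of $s$ completes the proof. ∎

## 6. Proofs of the theorems

### Proof of Theorem 3

Let $\Lambda=\sum_{q\in S}\psi(q)\sigma_{-s}(q)$. The left side is $O(\Lambda)$, so we may assume that $\Lambda$ is large.

*The functions $f_q$.* Write $2\psi(q)=j+2\psi_0(q)$, with $j\ge0$ an integer and $0\le\psi_0(q)<1/2$. Almost everywhere, $f_q$ equals $j$ plus a function of the same kind with radius $\psi_0(q)$ and another shift. So we may assume $0<\psi\le1/2$ on $S$ and $f_q=1_{A_q}$, keeping $\Lambda$ as an upper bound for the weighted sum.

Let $c_1\le1/2$ be a positive exponent valid in both Propositions 10 and 11, and put $w=\Lambda^{c_1/2}$. The $q$ with $\sigma_{-s}(q)>w$ contribute $O(\Lambda/w)$ to the norm. Remove them from $S$.

Call a pair *bad* if $h(q,r)>\Lambda^{1/4}$ and $D\le1/\Lambda$. To the bad pairs with $D\le h(q,r)^{-B}$, apply Proposition 10 with $M=2^j\Lambda^{1/4}$, $j\ge0$. To the other bad pairs, apply Proposition 11 with $t=2^{-j}/\Lambda$, $j\ge0$. Summing the geometric series gives sets $Z_q\subseteq A_q$ with
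$$Z:=\sum_q\lambda(Z_q)\ll\Lambda^{1-c_1/8}w_*,$$
where $w_*$ denotes any common upper bound for $\sigma_{-s}$ on $S$ with $1\le w_*\le w$. We take $w_*=\Lambda^{c_1/16}$, first removing the $q$ with $\sigma_{-s}(q)>w_*$, which contribute a further $O(\Lambda/w_*)$ to the norm. Thus $Z\ll\Lambda^{1-c_1/16}$, and $A_q\setminus Z_q$ is disjoint from $A_r\setminus Z_r$ for every bad pair.

Put $F=\sum_q1_{A_q\setminus Z_q}$ and $m=2\sum_q\psi(q)$. Bad pairs contribute nothing to $\int F^2$. Each $q$ has at most $\Lambda^{1/2}$ partners of height at most $\Lambda^{1/4}$, including itself, so those pairs contribute $O(\Lambda^{3/2})$.

All other pairs have $D>1/\Lambda$, and for them we use (13). Its main terms total at most $m^2$. Its error terms with $D>\Lambda^{1/2}$ total $O(\Lambda^{3/2})$. The rest lie in $O(\log\Lambda)$ ranges $t/2<D\le t$ with $1/\Lambda\le t\le\Lambda^{1/2}$. In each range, Proposition 7 with $\mu=\psi/t$ and $R=\Lambda/t$ gives
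$$\sum\frac{\psi(q)\psi(r)}D\ll t\,w\,(\Lambda/t)^{1+\varepsilon}\le\Lambda^{5/4+2\varepsilon}.$$
Hence $\int F^2\le m^2+O(\Lambda^{3/2})$. Since $\int F=m-Z$, it follows that $\int(F-m)^2\ll\Lambda^{3/2}+\Lambda Z$. Therefore
$$\Big\|\sum_q1_{A_q}-m\Big\|_{L^1}\ll Z+\Lambda^{3/4}+(\Lambda Z)^{1/2}.$$
Together with the terms removed earlier, this bounds the first norm in Theorem 3 by $O(\Lambda^{1-c_2})$, where $c_2=c_1/32$.

*The functions $f_q^*$.* Let $\operatorname{mob}$ denote the Möbius function. Then
$$f_q^*=\sum_{d\mid q}\operatorname{mob}(d)f_{q,d},\qquad f_{q,d}(x)=\#\Big\{b\in\mathbb Z:\Big|\frac qdx-b-\frac{\theta_q}d\Big|<\frac{\psi(q)}d\Big\}.$$
For fixed $d$, the denominators $q/d$ are distinct, and $\sum_q(\psi(q)/d)\sigma_{-s}(q/d)\le\Lambda$. The estimate just proved therefore applies to the family $(f_{q,d})_q$. Use it for $d\le z$. For $d>z$, use $\int f_{q,d}=2\psi(q)/d$ and (3). The second norm is then $O(z\Lambda^{1-c_2}+\Lambda z^{s-1})$. Take $z=\Lambda^{c_2/2}$. ∎

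### Proof of Theorem 1

Increasing $s$ preserves (2), so assume $0<s<1$. Choose $s'\in(s,1)$, let $c=c(s')$ be given by Theorem 3, and put $A=1+2/c$. For all large primes, $(1-p^{-s'})^{-A}\le1+p^{-s}$. Hence $\sigma_{-s'}(q)^A\ll\sigma_{-s}(q)$, and so $\sum\psi(q)/\sigma_{-s'}(q)^A=\infty$.

Fix $Q_0$ and $L\ge1$. There are $j\ge0$ and a finite set
$$S\subseteq\{q\ge Q_0:2^j\le\sigma_{-s'}(q)<2^{j+1}\}\quad\text{with}\quad\Psi_S:=\sum_{q\in S}\psi(q)\ge L\,2^{2j/c}.$$
Otherwise the tail of the last series would be at most $L\sum_j2^{-j}$. (A similar dyadic selection appears in [Y2].)

Since $\varphi(q)/q\gg1/\sigma_{-1}(q)\ge1/\sigma_{-s'}(q)$, the function $\sum_{q\in S}f_q^*$ has mean $\gg2^{-j}\Psi_S$. By Theorem 3, it vanishes on a set of measure
$$\ll\frac{(2^j\Psi_S)^{1-c}}{2^{-j}\Psi_S}\le L^{-c}.$$
Let $L\to\infty$. Then almost every $x$ has $f_q^*(x)>0$ for some $q\ge Q_0$. As $Q_0$ is arbitrary, $\lambda(W(\psi,\theta))=1$.

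For the second assertion we use the mass transference principle [BV]. It states that if $r_i\to0$, $\Phi(r)/r$ is monotonic, and $\limsup B(y_i,\Phi(r_i))$ has full Lebesgue measure in $\mathbb R$, then
$$\mathcal H^\Phi\big(I\cap\limsup B(y_i,r_i)\big)=\mathcal H^\Phi(I)\quad\text{for every interval }I.$$
Take the balls of radius $\psi(q)/q>0$ centred at the points $(a+\theta_q)/q\in[-q,q]$ with $\gcd(a,q)=1$. The full-measure hypothesis follows from periodicity and the first assertion, applied to $q\mapsto q\Phi(\psi(q)/q)$. ∎

**Remark.** Theorem 1 contains Yu's dimension theorem. Let $\psi\le1/2$ and $u_0=\inf\{u>0:\sum q(\psi(q)/q)^u<\infty\}$. Since $\sigma_{-1/2}(q)=q^{o(1)}$, Theorem 1 gives $\mathcal H^u(W(\psi,\theta))=\infty$ for $0<u<\min(1,u_0)$. The natural cover gives $\dim_HW_0(\psi,\theta)\le\min(1,u_0)$. So both sets have dimension $\min(1,u_0)$ for every $\theta$.

### Proof of Theorem 2

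We have $\sum_{q\le Q}\sigma_{-1/2}(q)\le\zeta(3/2)Q$. Since $\psi$ is non-increasing, partial summation gives
$$\sum_{q\le Q}\psi(q)\sigma_{-1/2}(q)\le\zeta(3/2)\Psi(Q).$$
By Theorem 3, both error terms have $L^1$ norm $O(\Psi(Q)^{1-c_0})$, where $c_0=c(1/2)$.

Put $b=4/c_0$, and let $Q_j$ be the least $Q$ with $\Psi(Q)\ge j^b$. Then $\Psi(Q_j)=j^b+O(\psi(1))$. By Markov's inequality, either error at $Q_j$ exceeds $\Psi(Q_j)^{1-c_0/2}$ in absolute value only on a set of measure $O(j^{-2})$. By the Borel–Cantelli lemma, for almost every $x$ this happens for only finitely many $j$.

The counting functions and the main terms are non-decreasing in $Q$. Between $Q_j$ and $Q_{j+1}$, the main terms change by $O(j^{b-1})=O(\Psi(Q_j)^{1-c_0/4})$. The theorem follows with $c=c_0/4$. ∎
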